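\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
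\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Polynomial bounds in the modular method]{Sums of two cubes, and polynomial bounds in the modular method over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To bound the exponent in a Fermat-type equation by the modular method, one must discard the newforms whose coefficient field is too large. The usual argument gives a bound exponential in the level. We prove a polynomial bound, over every totally real field and uniformly in its discriminant, for Frey curves and for Frey varieties with real multiplication. It follows that Fermat's Last Theorem holds over two-thirds of real quadratic fields for all prime exponents beyond a fixed power of the discriminant. Over $\Q$, at level $N$, our threshold is $O_\eps(N^{2+\eps})$. In particular, for almost all primes $q$, the equation
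$$
A^3+B^3=q^\alpha C^p
$$
has no coprime nonzero solutions once $p\gg_\eps q^{2+\eps}$; the previous range was $p\geq q^{2q}$.
\end{abstract}

\maketitle

\section{Introduction}

The modular method rarely solves an equation for all exponents. More often it shows that there are no solutions once the exponent is enormous. A typical example is
\begin{equation}\label{cubes}
A^3+B^3=q^\alpha C^p,\qquad ABC\neq0,\quad \gcd(A,B)=1,\quad \alpha\geq1,
\end{equation}
where $p$ and $q\geq5$ are primes. Let $S_0$ consist of the primes $q\geq 5$ for which some elliptic curve over $\Q$ of conductor $18q$, $36q$ or $72q$ has a rational point of order $2$ and a discriminant that is a square or $-3$ times a square. By work of Bennett, Luca and Mulholland \cite{BLM}, this set has $O(\sqrt x\log^2x)$ elements up to $x$. It is described explicitly in \cite{BBF}, where the following is proved.

\begin{theorem}[Bennett, Bruni, Freitas \cite{BBF}]\label{old}
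If \eqref{cubes} has a solution with $p\geq q^{2q}$, then $q\in S_0$.
\end{theorem}

The size of this bound has nothing to do with cubes. A solution gives a congruence modulo $p$ between a Frey-Hellegouarch curve and a newform $f$ of known level. If a coefficient $a_\ell(f)$ is irrational, then $p$ divides the nonzero norm of $a_\ell(f)-a$ for some small integer $a$. The degree of $a_\ell(f)$ may be comparable to the level, so that this norm may be exponentially large. The standard form of the argument is as follows.

\begin{theorem}[Kraus \cite{Kr}]\label{kraus}
Let $E/\Q$ be an elliptic curve for which $E[p]$ is irreducible, of Serre weight $2$ and conductor $N$. Let $\mu$ be the index of $\Gamma_0(N)$ in $\SL_2(\Z)$ and $g^+$ the number of weight $2$ newforms of level $N$. If
$$
p>\bigl(\sqrt{\mu/6}+1\bigr)^{2g^+},
$$
then $E[p]\cong E'[p]$ for an elliptic curve $E'/\Q$ of conductor $N$.
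\end{theorem}

The same norm argument is used over totally real fields; see \cite{FS}, the survey \cite{KS}, or the recent paper \cite{Fr}. There the number of newforms also grows like a power of the discriminant, so that even at a fixed level the bounds are exponential.

Our purpose is to remove this exponential loss in general. Let $K$ and $L$ be totally real fields, of degrees $d$ and $m$ and discriminants $D$ and $D_L$. Unless we specify another weight, a \emph{newform} is a cuspidal Hilbert newform over $K$ of parallel weight $2$ and trivial character. Let $\fp$ be a prime of $L$ above $p$, and let
$$
\rhobar:\Gal(\overline K/K)\longrightarrow \mathrm{GL}_2(\OO_L/\fp)
$$
be absolutely irreducible. We say that $\rhobar$ \emph{has small traces} if, for each prime $\fq\nmid p$ of $K$ at which it is unramified, there is $b_\fq\in\OO_L$ such that
\begin{equation}\label{small}
\Tr\rhobar(\Frob_\fq)\equiv b_\fq \pmod{\fp},\qquad |\sigma b_\fq|\leq \Nm\fq+1\ \text{ for all }\sigma:L\to\mathbb R.
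\end{equation}
The representations attached to Frey curves and varieties have this property (see Section \ref{frey}). Our main result says that level lowering modulo a polynomially large prime does not enlarge the coefficient field.

\begin{theorem}\label{main}
There is an effectively computable $\kappa$, bounded by a polynomial in $d$ and $m$, with the following property. Suppose that $\rhobar$ has small traces, that it arises from a newform of level $\fn$, and that
$$
p>(2DD_L\Nm\fn)^{\kappa}.
$$
Then $\rhobar$ arises from a newform of level dividing $\fn$ whose coefficients all lie in $L$.
\end{theorem}

For instance, the Frey varieties for signature $(r,r,p)$ have $K=L=\Q(\zeta_r)^+$. At levels dividing a fixed power of $2r$, the threshold is $\exp(r^{O(1)})$, whereas the norm argument is doubly exponential in $r$. Over $\Q$ we can be much more precise.

\begin{theorem}\label{mainQ}
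For each $\eps>0$ there is an effectively computable $c(\eps)$ such that, for $K=L=\Q$ and $\fn=(N)$, the conclusion of Theorem \ref{main} holds whenever $p>c(\eps)N^{2+\eps}$.
\end{theorem}

Up to the factor $N^\eps$, this is what the norm argument would give if every irrational newform had a quadratic coefficient field. We record three Diophantine consequences. All constants in them are effectively computable.

\begin{theorem}\label{app1}
If \eqref{cubes} has a solution with $p>c_1(\eps)q^{2+\eps}$, then $q\in S_0$.
\end{theorem}

The next statement is due to Mazur with an exponential bound (see \cite[\S15.5]{Co} and \cite{Kr}).

\begin{theorem}\label{app2}
If $q$ is an odd prime not of the form $2^n\pm1$ and $p>c_2(\eps)q^{2+\eps}$ is prime, then $x^p+q^\alpha y^p+z^p=0$ has no solution in nonzero integers.
\end{theorem}

Freitas and Siksek \cite{FS} proved Fermat's Last Theorem for $p>B_K$ over the totally real fields that satisfy a certain $S$-unit criterion. When $2$ is totally ramified, we make $B_K$ polynomial in the discriminant.

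\begin{theorem}\label{app3}
Suppose that all elliptic curves over $K$ are modular, that $2\OO_K=\fP^d$, and that every solution of $\lambda+\lambda'=1$ in $\OO_K[1/2]^\times$ satisfies $\max\{|v_\fP(\lambda)|,|v_\fP(\lambda')|\}\leq4d$. Then $x^p+y^p+z^p=0$ has no solution in $(K^\times)^3$ for any prime $p>(2D)^{c_3(d)}$.
\end{theorem}

The modularity hypothesis holds for $d\leq3$ by \cite{FLS} and \cite{DNS}. For quadratic fields, the $S$-unit condition is analysed in the proofs of \cite[Theorems 1 and 4]{FS}, and we obtain the following.

\begin{corollary}
There is an absolute constant $c_4$ such that Fermat's Last Theorem holds over $\Q(\sqrt n)$ for all primes $p>n^{c_4}$, for a set of squarefree $n\geq2$ of relative density $2/3$. This set contains every squarefree $n\equiv3\pmod 8$ and $n\equiv6,10\pmod{16}$.
\end{corollary}

The proofs never take the norm of a Hecke eigenvalue. From the $b_\fq$ we build a Fourier series $g$. It has small coefficients and is congruent to a modular form, although it need not be modular itself. In the manner of Thue and Siegel, we find modular forms $u$ and $v$ with small coefficients such that $gu\equiv v$. The congruence then forces equality in a long initial range. This makes $v/u$ a meromorphic Hecke eigenform, and we show that such an eigenform has no poles.

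We should say what is not done here. Our results dispose of the newforms with the wrong coefficient field, but not of those with the right one. They therefore do not settle \eqref{cubes} for $q\in S_0$, and they do not overcome the obstruction caused by trivial solutions.

The paper is organized as follows. Section \ref{frey} recalls what we need about Frey-Hellegouarch curves, and Section \ref{hilbert} contains estimates for Hilbert modular forms that are uniform in the field. In Section \ref{poles} we treat meromorphic eigenforms. Theorem \ref{main} is proved in Section \ref{finish}, Theorem \ref{mainQ} in Section \ref{overQ}, and Theorems \ref{app1}--\ref{app3} in Section \ref{applications}.

\section{Frey-Hellegouarch curves}\label{frey}

Let $E/K$ be an elliptic curve and $p\geq5$. If $E[p]$ is unramified at $\fq\nmid p$, then $E$ is semistable there. The trace of $\Frob_\fq$ on $E[p]$ is then $a_\fq(E)$ or $\pm(\Nm\fq+1)$, according as the reduction is good or multiplicative. Thus $E[p]$, if irreducible, has small traces with $L=\Q$. (Being odd, it is then absolutely irreducible.) The same reasoning applies, for $p>2m+1$, to the $\fp$-torsion of an $m$-dimensional abelian variety with real multiplication by $\OO_L$ over $K$. From the Hasse bound we also obtain the following.

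\begin{lemma}\label{compare}
Let $E,E'$ be elliptic curves over $K$ with $E[p]\cong E'[p]$. If $E'$ has good reduction at $\fq$ and $(\sqrt{\Nm\fq}+1)^2<p$, then $E$ has good reduction at $\fq$ and $a_\fq(E)=a_\fq(E')$.
\end{lemma}

To a solution of \eqref{cubes}, normalized as in \cite[\S2]{BBF}, one attaches the curve
$$
F\ :\ y^2=x^3+3ABx+B^3-A^3 .
$$
We take the following facts from that source. The curve $F$ has multiplicative reduction at $q$. Its conductor is $N\mathcal R$, where $N\in\{18q,36q,72q\}$ and $\mathcal R$ is squarefree and prime to $6q$. Its minimal discriminant is $-2^{-8}3^3q^{2\alpha}C^{2p}$ if $N=18q$, and $-2^43^3q^{2\alpha}C^{2p}$ otherwise. For $p\geq17$, $F[p]$ arises from a newform of level $N$. The point $(A-B,0)$ has order $2$, so that, at primes $\ell$ of good reduction,
\begin{equation}\label{mod4}
2\mid a_\ell(F),\qquad\text{and}\qquad a_\ell(F)\equiv\ell+1\pmod4\ \text{ if }\ \ell\equiv1\pmod 3.
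\end{equation}

\section{Uniform estimates for Hilbert modular forms}\label{hilbert}

\subsection{Notation}
Write $\fd$ for the different of $K$, and $e(x)=e^{2\pi ix}$. For even $k\geq2$, let $M_k\supset S_k$ be the spaces of modular forms and cusp forms of parallel weight $k$, level $\fn$ and trivial character. They live on the (possibly disconnected) variety
$$
Y=\PGL_2^+(K)\backslash\bigl(\HH^d\times\PGL_2(\mathbb A_{K,f})\bigr)/U_0(\fn).
$$
We normalize Fourier coefficients as in Shimura \cite[\S2]{Sh}. Each fractional ideal $\ft$ determines a standard cusp, at which $h\in M_k$ has the expansion $(\Nm\ft)^{k/2}h_\ft$, where
$$
h_\ft(z)=c_\ft(0,h)+\sum_{\nu\in\ft,\ \nu\gg0}c(\nu\ft^{-1},h)\,e(\Tr\nu z).
$$
Every component of $Y$ carries a standard cusp, and $(hh')_\ft=h_\ft h'_\ft$.

We call a family of Fourier series $(h_\ft)$ \emph{$x$-flat} if every exponent $\nu$ occurring in $h_\ft$ is totally positive with $\Nm(\nu\ft^{-1})>x$. Since $\Nm(\nu+\nu')\geq\Nm\nu$ for $\nu'\gg0$, this property survives multiplication by series whose exponents are zero or totally positive.

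The spaces $M_k$ and $S_k$ have bases with integer coefficients, and we write $M_k(R)$ and $S_k(R)$ for the forms with coefficients in a ring $R$. We use the $q$-expansion principle in the following form (see \cite{Ra}, \cite[\S5]{DR}): if $p\nmid D\Nm\fn$ and $h\in M_k(\Z)$ vanishes modulo $p$ at one standard cusp, then it does so at every standard cusp of the same component.

In weight $2$, the Hecke operator at $\fq\nmid\fn$ is
\begin{equation}\label{hecke}
(T_\fq h)_\ft(z)=\Nm\fq\cdot h_{\ft\fq}(z)+\frac1{\Nm\fq}\sum_{\beta}h_{\ft\fq^{-1}}(z+\beta),
\end{equation}
where $\beta$ runs over $(\ft\fd)^{-1}/\fq(\ft\fd)^{-1}$. The terms are the $\Nm\fq+1$ right translates of $h$ by the double coset. Multiplying the corresponding translates of $u\in M_k$, we obtain a form $P_\fq u\in M_{k(\Nm\fq+1)}$ with
$$
(P_\fq u)_\ft(z)=u_{\ft\fq}(z)\prod_\beta u_{\ft\fq^{-1}}(z+\beta).
$$
Finally, put
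$$
\mu=\Nm\fn\prod_{\fq\mid\fn}\Bigl(1+\frac1{\Nm\fq}\Bigr)\leq(\Nm\fn)^2\qquad\text{and}\qquad s(k)=D^2(k\mu)^d.
$$

\subsection{Three lemmas}
The first is a bound of Sturm type, proved by a maximum argument that goes back to Siegel.

\begin{lemma}\label{sturm}
If $h\in M_k$ is $s(k)$-flat, then $h=0$.
\end{lemma}

\begin{proof}
Suppose $h\neq0$. The product $H$ of the $\mu$ translates of $h$ under $\PGL_2(\widehat\OO_K)$ is a nonzero $s(k)$-flat form of level one and weight $w=k\mu$.

Points of the level one variety are rank two $\OO_K$-lattices $\Lambda\subset\C^d$, up to multiplication by $(\C^\times)^d$ and by fractional ideals. The point $z=x+iy$ in the coordinates at $\ft$ is $\OO_K+\ft\fd z$, of covolume $D^2\Nm\ft\Nm y$. By Minkowski's theorem, any $\Lambda$ contains $\lambda\neq0$ with $\prod|\lambda_j|^2\leq(4/\pi)^d\operatorname{covol}\Lambda$. Write $\Lambda\cap K\lambda=\fa\lambda$, where $\fa\supset\OO_K$, and replace $\Lambda$ by $\fa^{-1}\lambda^{-1}\Lambda$. This shows that every point has coordinates $(\ft,z)$ with
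\begin{equation}\label{reduced}
\Nm\ft\Nm y\geq(\pi/4)^dD^{-2}.
\end{equation}
As $H$ has no constant terms, the invariant function $(\Nm\ft\Nm y)^{w/2}|H_\ft(z)|$ therefore attains its maximum at some $(\ft,z)$ satisfying \eqref{reduced}.

Let $T=\Tr(\nu y)$ be minimal among the exponents $\nu$ of $H_\ft$. For $0<t<1$, apply the maximum principle to the bounded function $H_\ft(x+\zeta y)e(-T\zeta)$ on $\operatorname{Im}\zeta\geq t$. This gives $e^{2\pi T(1-t)}\leq t^{-wd/2}$. Letting $t\to1$, we find $T\leq wd/4\pi$, and so $\Nm\nu\Nm y\leq(w/4\pi)^d$. By \eqref{reduced}, $\Nm(\nu\ft^{-1})\leq D^2w^d=s(k)$, a contradiction.
\end{proof}

There are at most $\zeta(2)^dx^2$ integral ideals of norm up to $x$, so $\dim S_k\leq2^ds(k)^2$. For a component $X$ of $Y$, let $S_k^X$ be the space of cusp forms that vanish on the other components.

\begin{lemma}\label{dims}
There is an even $k$ with $4\leq k\leq52d^4$ such that, for every $X$, we have $S_k^X\neq0$ and $\dim S_{k+2}^X\leq2\dim S_k^X$.
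\end{lemma}

\begin{proof}
An elliptic point has a cyclic stabilizer of some order $n$ with $\cos(2\pi/n)\in K$. Let $n_K$ be the least common multiple of all $n$ with the latter property. For prime powers $n\geq5$, the fields $\Q(\zeta_n)^+$ have degree at least $n^{1/3}$, and they are linearly disjoint for distinct primes. Hence $12\leq n_K\leq12d^3$.

By Shimizu's formula (\cite{Sz}, \cite[Chapter II]{Fre}), for even $k\geq4$ the dimension of $S^X_k$ is $v_X(k-1)^d$, with $v_X>0$, plus elliptic and cuspidal terms depending only on $k$ modulo $2n_K$. Thus
$$
\dim S^X_{4+2n_Kj}=\dim S_4^X+v_X\bigl((3+2n_Kj)^d-3^d\bigr).
$$
This is a polynomial in $j$ of degree $d$ with nonnegative coefficients. From $j=2d$ to $j=2d+1$ it grows by a factor of at most $(1+1/2d)^d<2$. Take $k=4+4dn_K$. Multiplication by an Eisenstein series of weight $2n_K-2$ embeds $S_{k+2}^X$ in $S^X_{k+2n_K}$, and the result follows.
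\end{proof}

\begin{lemma}\label{basis}
Each $S_k^X$ has a basis of forms $h$ with integer coefficients satisfying $|c(\fm,h)|\leq2^ds(k)^{k+2}(\Nm\fm)^k$.
\end{lemma}

\begin{proof}
For $\fn'\mathfrak b\mid\fn$ and $\Nm\fa\leq s(k)$, consider the form whose coefficient at $\fm$ is
$$
\sum_f c(\fa,f)\,c(\fm\mathfrak b^{-1},f),
$$
summed over the normalized newforms $f$ of weight $k$ and level $\fn'$. These coefficients are Galois invariant algebraic integers. They obey the stated bound, by the trivial estimate $|c(\fm,f)|\leq(\Nm\fm)^k$. By Lemma \ref{sturm}, the matrix $(c(\fa,f))$ has rank equal to the number of $f$, so our forms span $S_k$. Projection to $S_k^X$ merely replaces some coefficients by zero.
\end{proof}

\section{Meromorphic eigenforms}\label{poles}

\begin{prop}\label{nopoles}
Let $\phi=v/u$, where $v\in M_{k+2}$ and $u\in M_k$ is nonzero on every component. If $T_\fl\phi=b\phi$ for some $b\in\C$ and some prime $\fl\nmid D\Nm\fn$, then $\phi\in M_2$.
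\end{prop}

We shall isolate a pole on the Bruhat--Tits tree, much as Rudnick and Sarnak \cite{RS} isolate a closed geodesic. The use of monodromy and dense Hecke orbits follows Edixhoven and Yafaev \cite{EY}.

\begin{proof}
Suppose that $Z\subset Y$ is an irreducible component of the polar divisor. Fix the adelic coordinates away from $\fl$ of a point of $Z$, and let the coordinate at $\fl$ vary. We obtain a union of components $G\backslash(\HH^d\times\mathcal T)$ of $Y$. Here $\mathcal T$ is the vertex set of the $(\Nm\fl+1)$-regular tree, and $G\subset\PGL_2^+(K)$ is an $\{\fl\}$-arithmetic group, bounded at all other finite primes. The form $\phi$ gives a $G$-equivariant family $(\phi_x)_{x\in\mathcal T}$ of meromorphic functions on $\HH^d$ with
\begin{equation}\label{tree}
\sum_{x\sim y}\phi_x=b\,\phi_y\qquad(y\in\mathcal T).
\end{equation}
Let $Z_0\times\{x_0\}$ be an irreducible component of the preimage of $Z$, and let $H\subset G$ be the stabilizer of $Z_0$. Let $\Sigma$ be the set of $x$ for which $\phi_x$ has a pole along $Z_0$. The polar divisor on $Y$ is algebraic, so it has finitely many components. Hence $\Sigma$ is a finite union of $H$-orbits.

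We claim that $H$ preserves a subtree $\mathcal A$ in which each vertex has a neighbour outside $\mathcal A$. Granting this, choose $x\in\Sigma$ as far as possible from $\mathcal A$, and a neighbour $y$ of $x$ that is farther. The other neighbours of $y$ are farther still. Exactly one term of \eqref{tree} then has a pole along $Z_0$, which is absurd.

If $H$ is bounded in $\PGL_2(K_\fl)$, it preserves a vertex or an edge, and the claim holds. Assume that it is unbounded. There are three cases.

\emph{(i) $d=1$.} Then $H$ fixes a point of $\HH$, so it lies in a torus. This torus splits at $\fl$, and we take $\mathcal A$ to be its apartment.

\emph{(ii) $d\geq2$ and $Z$ lies in no proper special subvariety.} By Andr\'e's normality theorem (\cite{An}; see also \cite{Mo}), the stabilizer $H_{x_0}$ is Zariski dense in the $\Q$-simple group $\operatorname{Res}_{K/\Q}\PGL_2$. Let $\ell$ be the rational prime below $\fl$. The Lie algebra of the $\ell$-adic closure of $H_{x_0}$ is then an ideal with nonzero projection to each simple factor. So the closure of $H$ in $\PGL_2(K_\fl)$ is open. Being unbounded, it contains $\PSL_2(K_\fl)$. Thus $H$ moves $x_0$ to every vertex at even distance, and $G\cap\PSL_2(K)\subset G_{x_0}H$. It follows that $\phi_{x_0}$ has a pole along $\gamma Z_0$ for every $\gamma\in G\cap\PSL_2(K)$. By strong approximation this group is dense in $\PSL_2(\mathbb R)^d$, so the case does not occur.

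\emph{(iii) $d\geq2$ and $Z$ lies in a proper special subvariety.} Being a divisor, $Z$ is itself special. Special subvarieties of positive dimension come from quaternion algebras over subfields $K_0\subset K$, and have dimension $[K_0:\Q]$. So $d-1$ divides $d$, whence $d=2$ and $Z$ is a Hirzebruch--Zagier curve. Then $H\subset\mathcal B^\times/\Q^\times$ for a quaternion algebra $\mathcal B/\Q$ split by $K$. If $\ell$ were split in $K$, boundedness at the conjugate of $\fl$ would give boundedness at $\fl$. So $\ell$ is inert, and $\mathcal B$ splits at $\ell$. Hence $H$ lies in a conjugate of $\PGL_2(\Q_\ell)$, which preserves a subtree of valency $\ell+1<\ell^2+1$.

This proves the claim, so $\phi$ is holomorphic on $Y$. For $d\geq2$, Koecher's principle completes the proof.

For $d=1$, write $\fl=(\ell)$ and suppose that $\phi$ has a pole at a cusp. Choose $\gamma_0\in\SL_2(\Z)$ so that $\phi|\gamma_0$ grows like $e^{\lambda y}$, with $\lambda>0$ maximal. Write $\gamma_0\operatorname{diag}(\ell,1)=\delta\gamma$ with $\delta$ integral and upper triangular, and $\gamma\in\SL_2(\Z)$. Then $(T_\ell\phi)|\gamma$ is the sum of $\ell(\phi|\gamma_0)(\ell\tau)$ and $\ell$ terms of size $O(e^{\lambda y/\ell})$. It grows like $e^{\ell\lambda y}$, so it cannot equal $b\,\phi|\gamma$.
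\end{proof}

\section{Finishing the proof of Theorem \ref{main}}\label{finish}

\subsection{The series $g$}
Replacing $\fn$ by a divisor, we assume that $\rhobar$ arises from a newform $f$ of level $\fn$, but from none of level properly dividing $\fn$. We also assume that $p\nmid2D\Nm\fn$. After conjugating $f$, we have $c(\fq,f)\equiv b_\fq$ for all $\fq\nmid p\fn$, modulo a fixed place above $\fp$. For $\fq\mid\fn$, recall that $c(\fq,f)\in\{0,\pm1\}$. Define $b_\fm\in\OO_L$ by the formal Euler product
$$
\sum_\fm b_\fm\fm^{-s}=\prod_{\fq\mid\fn}\bigl(1-c(\fq,f)\fq^{-s}\bigr)^{-1}\prod_{\fq\nmid p\fn}\bigl(1-b_\fq\fq^{-s}+\Nm\fq\cdot\fq^{-2s}\bigr)^{-1}.
$$
Let $g=(g_\ft)$ be the family of Fourier series with coefficients $b_\fm$ and no constant terms. By \eqref{small},
\begin{equation}\label{bm}
|\sigma b_\fm|\leq\sum_{\fa\mid\fm}\Nm\fa\leq(\Nm\fm)^2 .
\end{equation}
With $T_\fq$ defined by \eqref{hecke}, we have $T_\fq g=b_\fq g$ for all $\fq\nmid p\fn$.

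The reduction of $f$ lies in $S_2(\Z)\otimes\overline\F_p$. Apply to it an $\OO_L/\fp$-linear retraction $\overline\F_p\to\OO_L/\fp$, and lift the result to $\tilde g\in S_2(\OO_L)$. Then
\begin{equation}\label{gtilde}
c(\fm,\tilde g)\equiv b_\fm\quad\text{and}\quad T_\fq\tilde g\equiv b_\fq\tilde g\pmod\fp
\end{equation}
for $\fm$ prime to $p$ and $\fq\nmid p\fn$.

\subsection{Lifting to characteristic zero}

\begin{prop}\label{lift}
Let $u\in M_k(\Z)$ be nonzero modulo $p$ on every component, and let $v\in M_{k+2}(\OO_L)$. Suppose that $v\equiv\tilde gu\pmod\fp$ and that $v-gu$ is $M$-flat. Then $\phi=v/u$ satisfies $T_\fq\phi=b_\fq\phi$ for every $\fq\nmid p\fn$ with
\begin{equation}\label{range}
\Nm\fq\cdot s\bigl(k(\Nm\fq+2)+2\bigr)\leq M.
\end{equation}
If one such $\fq$ is prime to $D\Nm\fn$, then $\phi$ lies in $M_2$, has $\fp$-integral coefficients in $L$, and is congruent to $\tilde g$ modulo $\fp$.
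\end{prop}

\begin{proof}
The form $W=u\cdot P_\fq u\cdot(T_\fq-b_\fq)\phi$ is holomorphic, of weight $k(\Nm\fq+2)+2$. Since $T_\fq g=b_\fq g$, we may replace $\phi$ in this expression by $\phi-g=(v-gu)/u$. Then $W$ is a sum of products, each containing either $v-gu$ or one of its translates from \eqref{hecke}; the other factors are $u$ and its translates. So $W$ is $(M/\Nm\fq)$-flat, and it vanishes by Lemma \ref{sturm}. This proves the first assertion.

Under the last hypothesis, $\phi\in M_2$ by Proposition \ref{nopoles}. It is the unique solution in $M_2$ of the linear equation $\phi u=v$, so its coefficients lie in $L$ and have bounded denominators. By the $q$-expansion principle, no $u_\ft$ vanishes modulo $p$. The expansions at $\ft$ with coefficients in $\OO_L/\fp$ form an integral domain. Hence $(\phi-\tilde g)u\equiv0$ implies $\phi\equiv\tilde g$.
\end{proof}

\begin{lemma}\label{conclude}
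Let $\phi\in M_2$ have $\fp$-integral coefficients in $L$, with $\phi\equiv\tilde g\pmod\fp$. Let $\mathcal Q$ be a set of primes $\fq\nmid p\fn$ for which $T_\fq\phi=b_\fq\phi$. Then $\rhobar$ arises from a newform $f'$ of level $\fn$ with $c(\fq,f')=b_\fq$ for all $\fq\in\mathcal Q$. If $\mathcal Q$ contains every $\fq\nmid\fn$ of norm at most $s(2)$, then $f'$ has coefficients in $L$.
\end{lemma}

\begin{proof}
Consider the common kernel of the $T_\fq-b_\fq$, $\fq\in\mathcal Q$, on the forms in $M_2$ with $\fp$-integral coefficients in $L$. It contains $\phi$. By \eqref{gtilde}, $\phi$ is a nonzero eigenvector modulo $\fp$ for all $T_\fq$ with $\fq\nmid p\fn$. The lemma of Deligne and Serre \cite[Lemme 6.11]{DS} gives, after extending scalars, an eigenform in this kernel with congruent eigenvalues. These eigenvalues are not Eisenstein, since $\rhobar$ is absolutely irreducible. They thus belong to a newform $f'$, whose level is $\fn$ by minimality.

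Under the last hypothesis, $c(\fm,f')\in L$ whenever $\Nm\fm\leq s(2)$. By Lemma \ref{sturm}, $f'$ equals each of its conjugates over $L$.
\end{proof}

\subsection{The auxiliary forms}
Put $Q=2DD_L\Nm\fn$. In this subsection, $Q^{O(1)}$ denotes a quantity bounded by a power of $Q$ whose exponent is effectively bounded by a polynomial in $d$ and $m$. Take $k$ from Lemma \ref{dims}, and set
$$
R=Q^{2d},\qquad M=R\cdot s\bigl(k(R+2)+2\bigr)=Q^{O(1)}.
$$
We may assume that $p>M$.

Fix a component $X$. Let $u_1,\dots,u_{n_1}$ and $v_1,\dots,v_{n_2}$ be bases of $S_k^X$ and $S^X_{k+2}$ as in Lemma \ref{basis}, so that $n_1\geq1$ and $n_2\leq2n_1$.

The coefficient of a product at $\fm=\nu\ft^{-1}$ is a sum over the $\nu'\in\ft$ with $0\ll\nu'\ll\nu$. There are at most $2^d\Nm\fm$ of these. Indeed, if we cut each side of this box into $\lceil(\Nm\fm)^{1/d}\rceil$ equal parts, two elements in the same cell differ by an element of norm less than $\Nm\ft$.

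In view of \eqref{bm}, there is therefore $B=Q^{O(1)}$ with the following property. For real $x_i,y_j$ of absolute value at most $1$, the coefficients with $\Nm\fm\leq M$ of
$$
\sum x_iu_i,\qquad(\sigma g)\sum x_iu_i\qquad\text{and}\qquad\sum y_jv_j
$$
are at most $B$ in absolute value, for every $\sigma:L\to\mathbb R$.

Let $P=(\Nm\fp)^{1/m}$, so that $p^{1/m}\leq P\leq p$. For $(x,y)\in\Z^{n_1}\times\OO_L^{n_2}$, put $u=\sum x_iu_i$ and $v=\sum y_jv_j$. The condition $v\equiv\tilde gu\pmod\fp$ is an equation in $S^X_{k+2}(\OO_L)/\fp$, a group of order $P^{mn_2}$. It thus defines a lattice in $\mathbb R^{n_1+mn_2}$ of covolume at most $(D_L^{1/2}P^m)^{n_2}$. Put $U=(2B)^{2m}D_L$. Since $n_2\leq2n_1$, we have
$$
U^{n_1}\Bigl(\frac P{2B}\Bigr)^{mn_2}\geq(D_L^{1/2}P^m)^{n_2}.
$$
By Minkowski's theorem, the lattice has a nonzero point with $|x_i|\leq U$ and $|\sigma y_j|\leq P/2B$ for all $i,j,\sigma$.

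We may assume that $P>2UB$, since $(2UB)^m=Q^{O(1)}$. A coefficient of $v-gu$ with $\Nm\fm\leq M$ then lies in $\fp$, by \eqref{gtilde}, and all its conjugates are smaller than $P$ in absolute value. It therefore vanishes, and $v-gu$ is $M$-flat. If $u$ were zero, then $v$ would be zero by Lemma \ref{sturm}; so $u\neq0$. By the same lemma, $u$ has a nonzero coefficient of absolute value at most $UB<p$.

Summing over the components $X$, we obtain forms $u$ and $v$ as in Proposition \ref{lift}. Condition \eqref{range} holds whenever $\Nm\fq\leq R$. This range includes the primes above $D\Nm\fn+1$, and $R\geq s(2)$. Lemma \ref{conclude} now completes the proof of Theorem \ref{main}. \qed

\section{The proof of Theorem \ref{mainQ}}\label{overQ}

We keep the notation $g$, $\tilde g$ of Section \ref{finish}, with $K=L=\Q$ and minimal level $N$. Thus $s(k)=k\mu$ and $\mu\ll N\log\log N$. Fix $\eps>0$. By Theorem \ref{main} we may assume that $N$ is large in terms of $\eps$, and it suffices to treat $p>N^{2+7\eps}$. All estimates below are effective.

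We make two savings. First, in large weight the integral forms are much denser than Lemma \ref{basis} suggests. Second, we use Proposition \ref{lift} for a single prime, and obtain the other Hecke relations from Deligne's bound.

\subsection{Norms}
For $h\in M_k$, the function $h^\flat(\tau)=h(\tau/N)$ is modular for $\Gamma^0(N)$. The $\mu$ cosets $\Gamma^0(N)\gamma$ in $\SL_2(\Z)$ correspond to the top rows $(a:b)\in\mathbb P^1(\Z/N\Z)$. Write
$$
h^\flat|_k\gamma=\sum_{\nu\geq0}a_\gamma(\nu)e(\nu\tau),\qquad \nu\in w_\gamma^{-1}\Z,\quad w_\gamma=\frac N{\gcd(a^2,N)}.
$$
With $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, we have $a_{\gamma T}(\nu)=e(\nu)a_\gamma(\nu)$. The $T$-orbit of $\gamma$ is a cusp, of width $w_\gamma$. Let $\vec h=(h^\flat|_k\gamma)_\gamma$. This vector transforms under $\SL_2(\Z)$ by a permutation representation $\pi$. Using the Euclidean norm, set
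$$
I_h(y)=\frac1N\int_0^1|\vec h(x+iy)|^2dx=\frac1N\sum_{\gamma,\nu}|a_\gamma(\nu)|^2e^{-4\pi\nu y},\qquad\|h\|^2=I_h(1/2).
$$
The function $I_h$ is decreasing, so subharmonicity gives $|\vec h|^2\ll N\|h\|^2$ for $y\geq\sqrt3/2$. By modularity, we deduce that
\begin{equation}\label{growth}
\sum_n|c(n,h)|^2e^{-4\pi ny/N}\leq I_h(y)\ll y^{-2k}\|h\|^2\qquad(0<y\leq1).
\end{equation}

\subsection{The lattice of integral forms}
Let $\OO=\Z[\zeta_N]$, and let $\LL_k\subset M_k(\Z)\otimes\OO$ consist of the forms with $a_\gamma(\nu)\in(N/w_\gamma)\OO$ for all $\gamma$ and $\nu$. It has full rank. Conjugating $h$ by an automorphism of $\Q(\zeta_N)$ conjugates the $a_\gamma(\nu)$ and permutes the $\gamma$.

A \emph{jet} is a family $a=(a_\gamma(\nu))_{0\leq\nu<1}$ with $a_{\gamma T}(\nu)=e(\nu)a_\gamma(\nu)$. The jets form a space of dimension $\mu$, which we norm by $|a|^2=N^{-1}\sum|a_\gamma(\nu)|^2$. Let $\mathcal J$ be the module of jets with $a_\gamma(\nu)\in(N/w_\gamma)\OO$.

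\begin{lemma}\label{jets}
There is an absolute constant $k_0\geq16$ such that, for even $k\geq k_0$,
\begin{enumerate}
\item every jet $a$ is the jet of some $h\in M_k$ with $\|h\|\ll_k|a|$;
\item every element of $\mathcal J$ is the jet of an element of $\LL_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\vec a(\tau)=(\sum_{\nu<1}a_\gamma(\nu)e(\nu\tau))_\gamma$. The finite Parseval identity at each cusp gives $|\vec a(\tau)|\leq\sqrt N|a|$ on $\HH$. Form the Poincar\'e series
$$
\vec h=\sum_{\delta\in\pm\langle T\rangle\backslash\SL_2(\Z)}\pi(\delta)^{-1}\,\vec a|_k\delta .
$$
Then $\|h\|\ll_k|a|$. On the line $y=2$, the terms with $\delta\neq1$ contribute $O(2^{-k}\sqrt N|a|)$. The jet of $h$ is therefore $a+O(2^{-k}|a|)$. For large $k$, the linear map taking $a$ to this jet has an inverse of norm at most $2$.

(2) We first observe that a weakly holomorphic form $\psi$ of negative weight on $\Gamma^0(N)$, with coefficients in $\Q(\zeta_N)$, is integral at all cusps as soon as its coefficients with $\nu\leq0$ are. Otherwise, for some prime $\lambda$ of $\OO$, we could scale $\psi$ to be $\lambda$-integral and nonzero modulo $\lambda$, with those coefficients divisible by $\lambda$. The elementary symmetric functions of the $\psi|\gamma$ would be level one forms of negative weight with no pole modulo $\lambda$. They would thus vanish modulo $\lambda$, and so would every $\psi|\gamma$, a contradiction.

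Now fix a large integer $t$. Let $\Psi$ be the space of such $\psi$ that have weight $2-k$ and all exponents greater than $-t$, and write $\psi_\gamma(\nu)$ for their coefficients. By Serre duality (see \cite[Theorem 3.1]{Bo}), a $T$-compatible family $(a_\gamma(\nu))_{0\leq\nu<t}$ is the truncation of a form in $M_k$ precisely when
\begin{equation}\label{dual}
\sum_{\text{cusps }\gamma}\ \sum_{0\leq\nu<t}\frac{w_\gamma}Na_\gamma(\nu)\,\psi_\gamma(-\nu)=0\qquad\text{for all }\psi\in\Psi.
\end{equation}
Since $\Delta\psi$ has negative weight, the coordinates $\psi_\gamma(-\nu)$ with $1\leq\nu<t$ determine $\psi$. If they are integral then, by our observation, so is $\psi$. The integral $\psi$ thus form a direct summand of the free $\OO$-module on these coordinates.

Given a jet in $\mathcal J$, the part of \eqref{dual} with $\nu<1$ is an $\OO$-valued linear form on this summand. Extending it to the free module, we find $a_\gamma(\nu)\in(N/w_\gamma)\OO$ for $1\leq\nu<t$ such that \eqref{dual} holds. Finally, the modules of forms that satisfy the integrality condition for $\nu<t$ decrease with $t$, and eventually contain $\LL_k$ with finite index. So they equal $\LL_k$ for large $t$.
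\end{proof}

\begin{prop}\label{covol}
Let $k$ be even and large in terms of $\eps$, and let $N$ be large in terms of $k$ and $\eps$. Then the covolume of $M_k(\Z)$ with respect to $\|\cdot\|$ is at most $N^{\eps\dim M_k}$.
\end{prop}

\begin{proof}
Let $\LL$ be an $\OO$-lattice with a Hermitian norm at each embedding $\sigma$. Choose a maximal independent set $h_1,\dots,h_r$ and put
$$
V(\LL)^{\varphi(N)}=\frac{\prod_\sigma\|\sigma h_1\wedge\dots\wedge\sigma h_r\|}{[\LL:\sum\OO h_i]}.
$$
This is independent of the choice, and is multiplicative in exact sequences with the induced and quotient norms. The covolume we want is $V(M_k(\Z)\otimes\OO)\leq V(\LL_k)$.

By Khuri-Makdisi \cite[Theorem 5.1]{KM}, the forms of weight $k$ on $\Gamma(N)$ are spanned by products of Eisenstein series of weight one. After multiplication by $2N$, these series have coefficients in $\OO$ at every cusp, the $n$th coefficient having all its conjugates $O(N^2(n+1))$. Taking traces to $\Gamma^0(N)$ and applying Hadamard's inequality, we obtain $V(\LL_k)\leq N^{c_0\mu}$ for $k_0\leq k<k_0+12$, with $c_0$ absolute.

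For larger $k$, Lemma \ref{jets}(2) gives an exact sequence
$$
0\longrightarrow\Delta(N\tau)\,\LL_{k-12}\longrightarrow\LL_k\longrightarrow\mathcal J\longrightarrow0 .
$$
By Lemma \ref{jets}(1), $V(\LL_k)\leq e^{O_k(\mu)}V(\LL_{k-12})V(\mathcal J)$. For a prime power $r^j\mid N$, the proportion of cosets $(a:b)$ with $r^j\mid a$ is at most $r^{-j}$. Hence
$$
\log V(\mathcal J)=\frac12\sum_\gamma\log\frac N{w_\gamma}\leq\mu\sum_{r\mid N}\frac{\log r}{r-1}\ll\mu\log\log N .
$$
By induction, $\log V(\LL_k)\leq c_0\mu\log N+O_k(\mu\log\log N)$. The exact sequence also shows that $\dim M_k\geq(k-k_0-12)\mu/12$. Since $c_0$ is independent of $k$, the result follows.
\end{proof}

\subsection{The auxiliary forms}
Fix $k=k(\eps)$ so that Proposition \ref{covol} applies in weights $k$ and $k+2$. Put $n_1=\dim M_k$ and $n_2=\dim M_{k+2}$. We may assume that $n_1\geq\mu$, so that $n_2\leq\dim M_{k+12}=n_1+\mu\leq2n_1$. Set
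$$
M=N\lceil\log^{10}N\rceil .
$$
Embed $M_k(\Z)$ and $M_{k+2}(\Z)$ in $\mathbb R^{M+1}$ by their coefficients with $0\leq n\leq M$. By \eqref{growth} and Proposition \ref{covol}, their Euclidean covolumes are at most $N^{2\eps n_1}$ and $N^{2\eps n_2}$. The pairs $(u,v)$ with $v\equiv\tilde gu\pmod p$ form a sublattice of index $p^{n_2}$ in the product.

By Vaaler's theorem \cite{Va}, a central $n$-dimensional section of a cube of side $t$ has volume at least $t^n$. With $U=4N^{6\eps}$ we have
$$
U^{n_1}(p/2)^{n_2}\geq p^{n_2}N^{2\eps(n_1+n_2)}.
$$
So Minkowski's theorem gives a nonzero such pair with $|c(n,u)|\leq U$ and $|c(n,v)|\leq p/2$ for $n\leq M$. By \eqref{bm}, the corresponding coefficients of $gu$ are at most $UM^2<p/2$ in absolute value. As before, $v-gu$ is $M$-flat and $u\not\equiv0\pmod p$.

Choose a prime $\ell\nmid N$ with $\log N<\ell\ll\log N$. It satisfies \eqref{range}. By Proposition \ref{lift}, the form $\phi=v/u=\sum c_ne(n\tau)$ lies in $M_2$, and
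$$
\phi\equiv\tilde g\pmod p,\qquad T_\ell\phi=b_\ell\phi .
$$
As $u$ vanishes to order at most $k\mu$ at $\infty$, we have $c_n=b_n$ for $n\leq M/2$. By Sturm's theorem \cite{St}, all the $c_n$ are integers. Lemma \ref{conclude} and Deligne's bound give $|b_\ell|\leq2\sqrt\ell$. The Eisenstein eigenvalues of $T_\ell$ have modulus at least $\ell-1$, so $\phi$ is a cusp form.

\subsection{The size of $\phi$}

\begin{lemma}\label{petersson}
We have $\langle\phi,\phi\rangle:=\int_{\Gamma_0(N)\backslash\HH}|\phi|^2\,dx\,dy\leq N^{2+o(1)}$.
\end{lemma}

\begin{proof}
We first bound $\|\phi\|$. By Iwaniec's bound for Jacobsthal's function \cite{Iw1}, there is $J\asymp\log^2N$ such that, for each $(a:b)$, some $a+jb$ with $0\leq j\leq J$ is prime to $N$. Every coset therefore has a representative $T^r\delta_j$, where $r$ is taken modulo $N$ and $\delta_j=\left(\begin{smallmatrix}1&0\\-j&1\end{smallmatrix}\right)$.

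For $\tau=x+i/2$ with $0\leq x\leq1$, we have $|1-j\tau|\geq1/2$ and $\operatorname{Im}\delta_j\tau\geq y_0$, where $y_0\asymp J^{-2}$. By Parseval's identity modulo $N$ and Cauchy's inequality,
$$
\frac1N\sum_{r\bmod N}|\phi^\flat(\delta_j\tau+r)|^2\ll\frac1{y_0}\sum_n|c_n|^2e^{-2\pi ny_0/N}.
$$
The terms with $n\leq M/2$ contribute $O(M^3)$ to the last sum, by \eqref{bm}. By \eqref{growth}, the others contribute $O(e^{-\pi My_0/2N}y_0^{-4}\|\phi\|^2)$. Since $My_0/N\gg\log^6N$, summing over $j$ gives $\|\phi\|^2\leq N^{3+o(1)}+\frac12\|\phi\|^2$. Thus $\|\phi\|^2\leq N^{3+o(1)}$.

Next we control $\phi$ high in the cusps. The relation $T_\ell\phi=b_\ell\phi$ reads
$$
b_\ell\,\vec\phi(\tau)=\ell\,\Pi\,\vec\phi(\ell\tau)+\frac1\ell\sum_{j\bmod\ell}\Pi'\,\vec\phi\Bigl(\frac{\tau+jN}\ell\Bigr).
$$
Here $\Pi$ and $\Pi'$ are the permutations of the coordinates induced by $\operatorname{diag}(\ell,1)$ and $\operatorname{diag}(1,\ell)$ modulo $N$. The average over $j$ only deletes Fourier terms, so that
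$$
\ell\,I_\phi(\ell y)^{1/2}\leq2\sqrt\ell\,I_\phi(y)^{1/2}+I_\phi(y/\ell)^{1/2}.
$$
Put $\xi_j=(\ell^jI_\phi(\ell^j/2))^{1/2}$. Then $\xi_{j+1}\leq2\xi_j+\xi_{j-1}$, and hence $\xi_j\leq3^j\sqrt\ell\,\|\phi\|$.

The integral of $I_\phi$ from $\ell^j/2$ to $\ell^{j+1}/2$ is at most $\ell\xi_j^2$. Once $\ell^j\geq N$, the whole integral from $\ell^j/2$ to infinity is at most $\xi_j^2$, since all exponents of $\vec\phi$ are at least $1/N$. So only $j\ll\log N/\log\log N$ is needed, and
$$
\langle\phi,\phi\rangle\leq\frac1N\int_{1/2}^\infty I_\phi(y)\,dy\leq N^{-1+o(1)}\|\phi\|^2\leq N^{2+o(1)}.\qedhere
$$
\end{proof}

\subsection{Conclusion}
Any $\psi\in S_2$ satisfies $|c(n,\psi)|^2\ll n(1+n/N)\langle\psi,\psi\rangle$. This is because the strip $0\leq x\leq1$, $y>1/n$ covers $\Gamma_0(N)\backslash\HH$ at most $O(1+n/N)$ times \cite[Lemma 2.10]{Iw2}.

Let $r\nmid N$ be prime, with $r\leq s(2)=2\mu$. By Deligne's bound, $\langle T_r\phi,T_r\phi\rangle\leq4r\langle\phi,\phi\rangle$. For $n\leq2\mu$, Lemma \ref{petersson} and \eqref{bm} now give
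$$
|c(n,T_r\phi)|+|b_rc_n|\leq N^{2+o(1)}<p .
$$
The integers $c(n,T_r\phi)$ and $b_rc_n$ are congruent modulo $p$ by \eqref{gtilde}, so they are equal. By Lemma \ref{sturm}, $T_r\phi=b_r\phi$. Lemma \ref{conclude} completes the proof of Theorem \ref{mainQ}. \qed

\section{Some applications}\label{applications}

We shall use the following consequence of a theorem of Katz \cite{Ka}. If $4\mid\#E(\F_\fq)$ for almost all $\fq$, then $E$ is isogenous to a curve with full rational $2$-torsion. Indeed, Katz provides an isogenous curve with a group of four rational points. If this group is cyclic, we divide by its point of order $2$.

\subsection{Proof of Theorem \ref{app1}}
Let $F$ and $N$ be as in Section \ref{frey}. We may assume that $p>163$, so that $F[p]$ is irreducible by Mazur \cite{Ma}. Theorem \ref{mainQ} gives an elliptic curve $E/\Q$ of conductor $N'\mid N$ with $E[p]\cong F[p]$.

Lemma \ref{compare} shows that $q\mid N'$. At primes of additive reduction, $F$ and $F[p]$ have the same conductor exponent. If $N=18q$, then $F[p]$ is ramified at $2$, since the minimal discriminant has $2$-adic valuation congruent to $-8$ modulo $p$. Thus $N'=N$.

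Write $\sigma(n)$ for the sum of the divisors of $n$, and consider
$$
h=\sum_{n\equiv1\ (\mathrm{mod}\ 6),\ q\nmid n}\bigl(a_n(E)-\sigma(n)\bigr)e(n\tau).
$$
This is a modular form of weight $2$ on $\Gamma_0(72q^2)$, for which Sturm's bound is $24q(q+1)$. If $c_1(\eps)$ is large enough, Lemma \ref{compare} shows that $a_\ell(E)$ satisfies \eqref{mod4} for all $\ell\nmid6q$ up to this bound.

Now $a_{\ell^j}(E)$ and $\sigma(\ell^j)$ are the values at $a_\ell(E)$ and $\ell+1$ of one integer polynomial, which has the parity of $j$. They are therefore congruent modulo $4$, except possibly when $\ell\equiv2\pmod3$ and $j$ is odd, in which case both are even. An integer $n\equiv1\pmod3$ has an even number of exceptional prime powers. So $h\equiv0\pmod4$ up to Sturm's bound, and hence identically.

Taking $n=\ell^2$, we see that $a_\ell(E)$ is even for every $\ell\nmid6q$. So $E$ has a model $y^2=x^3+ax^2+bx$. Taking $n=\ell$, we see that $4\mid\#E(\F_\ell)$ for every such $\ell\equiv1\pmod3$. As in \cite[\S4]{BBF}, this means that $a^2-4b$ or $b$ is a square modulo $\ell$. A group is not a union of two proper subgroups, so by Chebotarev's theorem one of these two numbers is a square in $\Q(\sqrt{-3})$. Up to squares, they are the discriminants of $E$ and of $E/\langle(0,0)\rangle$. Hence $q\in S_0$. \qed

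\subsection{Proof of Theorem \ref{app2}}
By Fermat's Last Theorem we may assume that $0<\alpha<p$, and then that the three terms are coprime. The usual Frey curve has full $2$-torsion, and its $p$-torsion is irreducible and arises at level $2q$ \cite[\S15.5]{Co}. Theorem \ref{mainQ} gives a congruent elliptic curve $E$. Its conductor is exactly $2q$, since the representation is ramified at $2$ and $q$.

Apply Lemma \ref{compare} and Sturm's theorem to $\sum_{\gcd(n,2q)=1}(a_n(E)-\sigma(n))e(n\tau)$, which has level $4q^2$. We find that $4\mid\#E(\F_\ell)$ for all $\ell\nmid2q$. So some curve of conductor $2q$ has full $2$-torsion. As Mazur observed (loc.\ cit.), this forces $q=2^n\pm1$. \qed

\subsection{Proof of Theorem \ref{app3}}
We follow the strategy of \cite{FS}, making each step polynomial. Call a quantity \emph{small} if it is at most $(2D)^c$, with $c$ effectively computable in terms of $d$. We assume throughout that $p$ exceeds the finitely many small quantities that occur.

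\subsubsection{The curves}
Let $x^p+y^p+z^p=0$ with $xyz\neq0$, and let $\mathfrak g$ be the fractional ideal $(x,y,z)$. By Minkowski's second theorem, $\mathfrak g^{-1}$ has a $\Z$-basis $\omega_1,\dots,\omega_d$ for which the integral ideals $\fm_i=\omega_i\mathfrak g$ have small norm. No prime divides all the $\fm_i$. The curves
$$
E_i\ :\ Y^2=X\bigl(X-(\omega_ix)^p\bigr)\bigl(X+(\omega_iy)^p\bigr)
$$
are quadratic twists of one another. Away from $2\fm_i$, the curve $E_i$ is semistable, and its discriminant has valuations divisible by $p$.

For any curve with Legendre parameter $\lambda\in K$, put $t=\max\{|v_\fP(\lambda)|,|v_\fP(1-\lambda)|\}$. Since $\fP$ has residue field $\F_2$, we have $t>0$, and
\begin{equation}\label{vj}
v_\fP(j)=8d-2t .
\end{equation}
For $E_i$, the number $t$ is a multiple of $p$. So $E_i$ is potentially multiplicative at $\fP$, and inertia at $\fP$ acts on $E_i[p]$ through a group of order divisible by $p$.

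\subsubsection{Irreducibility}
We use isogeny characters, as in \cite{Ma} and \cite{Mom}, but evaluate them only at rational integers. Suppose that $E_1[p]$ has composition factors $\theta$ and $\theta'$. Then $\theta^2$ is unramified away from $p$, since locally $E_1$ is a quadratic twist of a semistable curve. For $\fq\nmid p$, the value $\theta^2(\Frob_\fq)$ is congruent to a number $\beta_\fq$. This is $1$, or $(\Nm\fq)^2$, or an algebraic integer of degree at most $2$ whose conjugates have modulus $\Nm\fq$.

Since $p\nmid D$, the restriction of $\theta$ to inertia at a prime above $p$ is trivial or cyclotomic. Let $a$ be the sum of the residue degrees of the primes at which it is cyclotomic. For a rational prime $r\neq p$, Artin reciprocity gives
\begin{equation}\label{recip}
\prod_{\fq\mid r}\beta_\fq^{\,v_\fq(r)}\equiv r^{2a}
\end{equation}
modulo a place above $p$. For $r=2$ the left side is $1$ or $4^d$. So $a\in\{0,d\}$, and after exchanging $\theta$ and $\theta'$ we may take $a=0$.

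For $r\leq\sqrt D$, the difference of the two sides of \eqref{recip} has small norm, so it is zero. This forces $\beta_\fq=1$ for all $\fq\mid r$. By Minkowski's bound these primes generate the class group, so $\theta^2=1$. A quadratic twist of $E_1$, or of a curve isogenous to it, then has a $K$-point of order $p$. This contradicts Merel's theorem \cite{Me}.

\subsubsection{Conclusion}
By level lowering \cite[Theorem 7]{FS}, $E_i[p]$ arises from a newform whose level is supported on $2\fm_i$ and has small norm. By Theorem \ref{main} we may take this newform to have rational coefficients. By \cite[Corollary 2.2]{FS}, applied at $\fP$, it comes from an elliptic curve $E_i'/K$. Thus $E_i'[p]\cong E_i[p]$, and $E'_i$ has good reduction away from $2\fm_i$.

The action of inertia shows that $E_1'$ is potentially multiplicative at $\fP$. Let $\fq\mid\fm_1$ be odd, and choose $i$ with $\fq\nmid\fm_i$. A quadratic twist of $E_1'$ has the same $p$-torsion as $E_i'$, so it has good reduction at $\fq$ by Lemma \ref{compare}. Hence $E_1'$ has potentially good reduction away from $\fP$.

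Let $n$ be the product of the rational primes dividing $2\Nm\fm_1$, and put
$$
K'=K\bigl(E_1'[4],\zeta_{d+1},n^{1/(d+1)}\bigr).
$$
This Galois extension has small discriminant, and every prime dividing $n$ ramifies in it. By Lagarias, Montgomery and Odlyzko \cite{LMO}, each class of $\Gal(K'/K)$ is the Frobenius class of an unramified prime $\fq$ of small norm. For these primes, Lemma \ref{compare} gives
$$
\#E_1'(\F_\fq)=\#E_1(\F_\fq)\equiv0\pmod4.
$$
The left side is determined modulo $4$ by the action of Frobenius on $E_1'[4]$. So $4\mid\#E_1'(\F_\fq)$ for almost all $\fq$, and $E_1'$ is isogenous to a curve with full $2$-torsion.

The $j$-invariant of that curve is integral away from $\fP$, so its Legendre parameter satisfies $\lambda,1-\lambda\in\OO_K[1/2]^\times$. By hypothesis and \eqref{vj}, $v_\fP(j)\geq0$. This contradicts potentially multiplicative reduction at $\fP$, and completes the proof. \qed

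\end{document}
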